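\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\gb}{\bar g}
\newcommand{\ve}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf A COLLAPSE CRITERION FOR PAST-TRIVIAL DILATON WAVES,\\ SHARP AT WEAK AMPLITUDE}

\vspace{1cm}
{\bf ABSTRACT}
\end{center}

Pre-big bang cosmology begins with the gravitational collapse of waves coming in from past null infinity. For spherical dilaton waves we show that collapse is governed by one explicit, scale-invariant, quadratic functional $P$ of the incoming news: its variance, summed logarithmically over all time scales. We prove that:
i) at any amplitude, a singularity forms if $P$ exceeds one absolute constant, and none forms if $P$ stays below another;
ii) for weak waves the two constants merge, and the threshold is $P=1$;
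iii) a train of $k$ oscillations of small amplitude $\ve$ has its threshold at $\ve^2\log k\simeq1$, and a stationary ergodic bath collapses with probability one, however weak it is.
The variance criterion of Buonanno, Damour and Veneziano is thus sufficient for collapse, with an absolute constant, but is not necessary with any positive constant.

\section{INTRODUCTION}

How strong does a wave have to be in order to collapse? One would expect its dimensionless amplitude to be of order one. We shall see that any amplitude will do if the wave lasts long enough, and we shall compute how long that is.

The question matters for the pre-big bang scenario. Under the postulate of Asymptotic Past Triviality \cite{BDV,GV}, the Universe starts as a bath of incoming massless waves, and dilaton-driven inflation is the string-frame picture of their collapse. The central claim of \cite{GV} is that such inflation is no less generic than collapse itself. Which past-trivial data do collapse is left largely open there.

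In spherical symmetry the data are a single function of advanced time, the news $N(v)$. Let $\sigma_v(T)$ be its variance on $[v-T,v]$, and let $S$ be the largest such variance:
\begin{equation}
\sigma_v(T)=\min_c\frac1T\int_{v-T}^{v}(N-c)^2\,dv' ,\qquad S=\sup_{v,T}\sigma_v(T).
\end{equation}
On the basis of second-order perturbation theory, Buonanno, Damour and Veneziano \cite{BDV} proposed that collapse occurs when $S$ exceeds a number of order one. Madden \cite{Madden} found numerical indications that long trains of weak waves violate this rule, and suggested that arbitrarily weak trains might collapse.

The rigorous results are of two kinds. Christodoulou \cite{C91} showed that a shell of relative width $\Delta$ on an outgoing cone forms a trapped surface if its mass-to-radius ratio exceeds a quantity of order $\Delta\log(1/\Delta)$. Because of the logarithm, this condition has no useful limit at past null infinity, although Dafermos \cite{Daf} used it to construct black holes with a complete regular past. In the other direction, small data do not collapse. This was proved for small total variation by Christodoulou \cite{C93}, and for a class with large total variation, posed also at past null infinity, by Luk, Oh and Yang \cite{LOY}. Shen and Wan \cite{SW} have recently found the sharp decay and regularity thresholds for small-data stability, reaching borderline decay and half a derivative. The two kinds of result measure the data in different ways, and they do not locate the transition.

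We propose to add up the variances at different scales instead of taking the largest:
\begin{equation}
P(v)=2\int_0^\infty\sigma_v(T)\,\frac{dT}{T},\qquad P_*=\sup_vP(v).
\label{P}
\end{equation}
The heuristic reason is simple. A wave that has fallen to a depth where clocks are slowed by a factor $g$ has its variance blueshifted to $\sigma/g^2$. Each e-fold in radius then lowers $\log g$ by $\sigma/g^2$, and so lowers $g^2$ by $2\sigma$. At the centre $g^2\simeq1-P$, which cannot continue beyond $P=1$.

We shall turn this into a proof. The main new results are a sufficient condition for collapse in terms of the news alone, valid at any amplitude, and the exact weak-wave threshold from both sides. Near that threshold the metric is far from flat, so this is not a small-data problem. The importance of the central blueshift goes back to Christodoulou's work on cosmic censorship \cite{C99}. A steady high-frequency train is related to the static two-stream null-dust solution of Gergely \cite{Ger}.

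\section{Past-trivial data and their fate}

\subsection{Field equations}

In the Einstein frame, with $G=1$, the tree-level equations are $R_{\mu\nu}=\frac12\partial_\mu\phi\,\partial_\nu\phi$ and $\Box\phi=0$. We use ingoing Bondi coordinates,
\[
ds^2=-g\gb\,dv^2+2g\,dv\,dr+r^2d\omega^2 .
\]
A bar denotes the radial mean, $\bar F=r^{-1}\int_0^rF\,d\rho$. With $\phi_{in}$ the asymptotic value of the dilaton, put
\[
\chi=\tfrac12(\phi-\phi_{in}),\qquad h=\partial_r(r\chi),\qquad w=r\chi_r=h-\bar h,\qquad q=g-\gb=r\gb_r .
\]
For a regular centre the field equations reduce to \cite{C86,BDV}
\begin{equation}
g=\exp\Big(-\int_r^\infty w^2\,\frac{d\rho}{\rho}\Big),\qquad
Dh=-\frac{qw}{2r},\qquad D=\partial_v+\frac{\gb}{2}\,\partial_r .
\label{eom}
\end{equation}
The integral curves of $D$ are the outgoing light rays, which we call simply rays. The central redshift factor is $g_0(v)=g(v,0)$, and the mass function is $m=rq/(2g)$. We have
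\begin{equation}
0<g_0\le\gb\le g\le1,\qquad rq=\int_0^r gw^2d\rho,\qquad m_r=\frac{\gb w^2}{2g},\qquad 2m<r .
\label{basic}
\end{equation}
In particular $g$, $\gb$, $rq$ and $m$ are non-decreasing in $r$.

Integrating the wave equation in $r$ gives
\begin{equation}
\xi:=2rD\chi=-\int_0^r\gb w\,\frac{d\rho}{\rho}.
\label{xi}
\end{equation}
At past null infinity $\phi=\phi_{in}+f(v)/r+o(1/r)$ with $f=2\int_0^\infty h\,dr$. The news is $N=f'$, so the boundary condition is
\begin{equation}
\xi(v,\infty)=N(v).
\label{bc}
\end{equation}
Throughout, $N$ is locally Lipschitz and vanishes for $v\le0$. A solution is \emph{regular up to} $v_0$ if $h=0$ for $v\le0$ and $h(v,\cdot)$ is bounded in $H^1\cap W^{1,\infty}(0,\infty)$ for $v\le v_0$. In Section 4 we prove the following.

\begin{proposition}\label{local}
There is a unique maximal regular solution, defined for $v<v_*$, where $0<v_*\le\infty$. If $v_*<\infty$, then $\partial_r^2(r\phi)$ is unbounded in every neighbourhood of $(v,r)=(v_*,0)$.
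\end{proposition}

We say that the data \emph{collapse} if $v_*<\infty$, that is, if the centre becomes singular at a finite advanced time.

\subsection{The criterion}

\begin{theorem}[Any amplitude]\label{T1}
There are absolute constants $0<P_-\le P_+<\infty$ such that:
\begin{itemize}
\item[(i)] if $P(v_0)>P_+$, then $v_*\le v_0$;
\item[(ii)] if $P_*\le P_-$, then $v_*=\infty$.
\end{itemize}
\end{theorem}

\begin{theorem}[Weak waves]\label{T2}
For every $\theta\in(0,1)$ there is a $\delta>0$ such that, whenever $S\le\delta$:
\begin{itemize}
\item[(i)] if $P(v_0)\ge1+\theta$, then $v_*\le v_0$;
\item[(ii)] if $P_*\le1-\theta$, then $v_*=\infty$ and $|g_0(v)^2-1+P(v)|\le\theta/2$ for all $v$.
\end{itemize}
\end{theorem}

The number $\delta$ does not depend on the shape, spectrum or duration of the wave. Since $S\le\sup N^2$, Theorem \ref{T2} covers all news of small amplitude. Theorem \ref{T1}(ii) is a small-data statement of the same type as those in \cite{C93,LOY,SW}. We include it to show that one functional controls both sides.

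We shall often use the fact that $T\sigma_v(T)$ is non-decreasing in $T$. Inserted in (\ref{P}), it gives $P(v)\ge2\sigma_v(T)$, and hence
\begin{equation}
S\le P_*/2 .
\label{SP}
\end{equation}

\subsection{Transport along rays}

From (\ref{eom}) and (\ref{xi}),
\begin{equation}
Dw=-\frac{qw+\xi}{2r}.
\label{Dw}
\end{equation}
The rule $D\int_r^\infty F\,d\rho=\int_r^\infty(DF+\frac12\gb_\rho F)\,d\rho$ then gives
\begin{equation}
D\log g=\int_r^\infty\Big(\xi w+\frac12gw^2\Big)\frac{d\rho}{\rho^2}.
\label{Dg}
\end{equation}
Next, $D(r\gb)=r\gb\,D\log g+\frac12(g\gb-\xi^2)$. Indeed, both sides equal $g_0^2/2$ at $r=0$, and both have $r$-derivative $Dg+\frac12g\gb_r$. Equivalently,
\begin{equation}
D\gb=\gb\,D\log g+\frac{\gb q-\xi^2}{2r},\qquad Dm=\frac X4,\qquad X:=\frac{\xi^2}{g}.
\label{Dm}
\end{equation}

To connect $\xi$ with the news, put $Z=N-\xi=-\int_r^\infty\gb w\,d\rho/\rho$. Apply the same rule, use $(\xi/\rho)_\rho=-(\gb w+\xi)/\rho^2$, and integrate by parts. The result is
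\begin{equation}
DZ=\frac{\gb\xi}{2r}+E,\qquad E=\int_r^\infty\Big(\frac{q\xi}{2\rho}-wD\gb\Big)\frac{d\rho}{\rho},
\label{DZ}
\end{equation}
or, in another form,
\begin{equation}
D(rZ)=N\,Dr+rE .
\label{DrZ}
\end{equation}
Up to the cubic term $E$, then, $Z$ is the running mean of the news along a ray. The right-hand sides above are continuous for $r>0$, so these identities hold along every ray.

\section{Collapse as a cumulative instability}

In this section the solution is regular up to $v_0$. We write $\sigma=\sigma_{v_0}$, and $C$ denotes absolute constants. The aim is to bound the news that can have preceded a regular light cone.

\subsection{A bound at any amplitude}

On each cone $v=\mathrm{const}$ we measure the field at scale $r$ by
\begin{equation}
A(r)=\int_0^\infty\min\Big\{\frac\rho r,\Big(\frac r\rho\Big)^{1/2}\Big\}\,dg(\rho)
=\frac32\int_r^\infty\Big(\frac r\rho\Big)^{1/2}q(\rho)\,\frac{d\rho}{\rho},
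\label{A}
\end{equation}
where $dg=gw^2d\rho/\rho$. The two forms agree because $rq=\int_0^r\rho\,dg$. The first form shows that, for $s\ge1$,
\begin{equation}
q\le A\le1,\qquad s^{-1}A(r)\le A(sr)\le s^{1/2}A(r),\qquad \int_0^\infty A\,\frac{dr}r=3(1-g_0).
\label{Aprop}
\end{equation}
We write $A_0(r)=A(v_0,r)$.

\begin{lemma}\label{L1}
With $Y=A+X$, at every point
\[
|D\log g|\le\frac{CY}{r},\qquad |D\gb|\le\frac{CgY}{r},\qquad |E|\le\frac{CA^{1/2}Y}{r}.
\]
\end{lemma}

\begin{proof}
Let $\rho=sr$ with $s\ge1$. Then $g(\rho)-g(r)\le s^{1/2}A(r)$. By (\ref{xi}) and Cauchy--Schwarz,
\[
|\xi(\rho)-\xi(r)|^2\le g(\rho)\,\big(g(\rho)-g(r)\big)\log s .
\]
Hence $Y(\rho)\le Cs^{2/3}Y(r)$. The bracket in (\ref{Dg}) is at most $X/2+gw^2$ in modulus, and $\int_r^\infty dg/\rho\le A(r)/r$. This proves the first bound. The second follows from (\ref{Dm}).

For the two terms of $E$, with $A$ and $Y$ evaluated at $r$, we find
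\[
\int_r^\infty q|\xi|\,\frac{d\rho}{\rho^2}\le\frac{CAY^{1/2}}r\int_1^\infty s^{-1/6}\,\frac{ds}s
\]
and
\[
\int_r^\infty|wD\gb|\,\frac{d\rho}\rho\le\frac{CY}r\int_1^\infty g|w|s^{-1/3}\,\frac{ds}s
\le\frac{CY}r\Big(\int_r^\infty s^{-1/2}dg\Big)^{1/2}.
\]
Both are at most $CA^{1/2}Y/r$.
\end{proof}

\begin{proposition}\label{crude}
For all $T>0$, $\ \sigma(T)\le CA_0(T)$.
\end{proposition}

\begin{proof}
Follow the ray through $(v_0,R)$ for $v_0-R\le v\le v_0$. On it $r\ge R/2$, and (\ref{Dm}) gives $\int X\,dv\le4m(v_0,R)\le2R$. By Lemma \ref{L1}, $\int|D\log g|\,dv\le C$. Since $m$ increases along the ray and $q=2gm/r$, we obtain on this segment
\[
g\le Cg(v_0,R),\qquad q\le Cq(v_0,R).
\]
Any point $(v,\rho)$ with $0\le v_0-v\le\rho$ lies on such a segment, with $\rho\le R\le3\rho/2$. As $rq$ is non-decreasing, $q(v,\rho)\le Cq(v_0,2\rho)$. By (\ref{A}) and (\ref{Aprop}),
\[
A(v,r)\le CA_0(r)\qquad\text{for }0\le v_0-v\le r .
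\]

Now take $R=2T$ and $v_0-T\le v\le v_0$, so that $3T/2\le r\le2T$. On this segment
\[
\int\xi^2dv\le Cg(v_0,R)\,m(v_0,R)\le CTA_0(T).
\]
By (\ref{DZ}) and Lemma \ref{L1}, $\int|DZ|\,dv\le CA_0(T)^{1/2}$. Since $N=\xi+Z$, the claim follows.
\end{proof}

Integrating over $dT/T$ and using (\ref{Aprop}), we get
\begin{equation}
P(v_0)\le P_+\,\big(1-g_0(v_0)\big)
\label{univ}
\end{equation}
with an absolute constant $P_+$. This proves Theorem \ref{T1}(i).

\subsection{One weak scale}

To find the sharp constant we need a precise comparison at scales where $A_0$ is small. Nothing is assumed about much smaller scales, where the field may be strong.

\begin{lemma}\label{L2}
Let $0<\eta<1$ and $0<\beta\le1/4$. There are constants $\ve_0\in(0,\eta]$ and $K$, depending only on $\eta$ and $\beta$, with the following property. Suppose that
\[
\gamma:=\gb(v_0,R)\ge\eta,\qquad a:=A_0(R)\le\ve_0 .
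\]
Put $\ell=\ell(R)=2R/\gamma$. Let $m_\beta(R)$ be the mass at the point where the ray through $(v_0,R)$ has radius $\beta R$. Then
\begin{align}
(1-2\beta^2)\,\sigma\big((1-2\beta^2)\ell\big)&\le\gamma\,q(v_0,R)+Ka^2,\label{up}\\
(1-3\beta)\,\gamma\,q(v_0,R)&\le\sigma(\ell)+\frac{6m_\beta(R)}R+Ka^2.\label{down}
\end{align}
\end{lemma}

\begin{proof}
Here $K$ and the constants in $O(\cdot)$ depend only on $\eta$ and $\beta$.

\emph{The metric along the ray.} Follow the ray backwards for as long as $r\ge\beta^2R$ and $v_0-v\le4R/\eta$. Put $L=1+2/(\eta\beta^2)$. For $\rho\ge r(v)$ we have $\rho+(v_0-v)/2\le L\rho$ and $L\rho\ge R$. The monotonicity of $m$ gives
\[
q(v,\rho)\le\frac{2m(v_0,L\rho)}\rho\le\frac L\eta\,q(v_0,L\rho).
\]
By (\ref{A}) and (\ref{Aprop}), $A=O(a)$ on the segment. Also $\int X\,dv\le4m(v_0,R)=O(Ra)$. Lemma \ref{L1} now yields
\[
\int|D\gb|\,dv=O(a),\qquad\int|E|\,dv=O(a^{3/2}).
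\]
Thus $\gb$ and $g$ both equal $\gamma(1+O(a))$. For small $\ve_0$ we have $\gb>\eta/2$, so the radius $\beta^2R$ is reached before the time limit. The advanced time this takes is
\begin{equation}
t=(1-\beta^2)\,\ell\,(1+O(a))\in\big[(1-2\beta^2)\ell,\ \ell\big].
\label{t}
\end{equation}

\emph{The mass.} Parametrize the segment by $r\in J=[\beta^2R,R]$. Let $y$ solve $(ry)'=N$, with $y=Z$ at $r=\beta^2R$, and put $\zeta=N-y=ry'$. By (\ref{DrZ}), $\zeta-\xi=Z-y=O(a^{3/2})$. Along the ray $dm/dr=\xi^2/(2g\gb)$ and $m=O(Ra)$. Hence, for $r\in J$,
\begin{equation}
\int_{\beta^2R}^{r}\zeta^2d\rho=2\gamma^2\big[m(r)-m(\beta^2R)\big]+O(Ra^2).
\label{flux}
\end{equation}
At the end point, $2\gamma^2m(R)=R\gamma\,q(v_0,R)+O(Ra^2)$.

\emph{The variance.} For every constant $c$ we have $(N-c)^2=\zeta^2+[r(y-c)^2]'$. Integrating and minimizing over $c$ gives
\[
W:=\min_c\int_J(N-c)^2dr=\int_J\zeta^2dr-\frac{\beta^2R}{1-\beta^2}\Big(\int_J\zeta\,\frac{dr}r\Big)^2 .
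\]
Split the last integral at $\beta R$ and apply Cauchy--Schwarz. The subtracted term is then at most $3\int_{\beta^2R}^{\beta R}\zeta^2dr+3\beta\int_J\zeta^2dr$. With (\ref{flux}),
\[
(1-3\beta)R\gamma\,q(v_0,R)-6m_\beta-KRa^2\le W\le R\gamma\,q(v_0,R)+KRa^2 .
\]
Finally, $dr=\frac12\gamma(1+O(a))\,dv$, so $\frac12\gamma\,t\sigma(t)=W+O(Ra^2)$. Both claims follow from (\ref{t}) and the monotonicity of $T\sigma(T)$.
\end{proof}

\subsection{Adding up the scales}

Fix $\eta$, $\beta$ and $0<\ve\le\ve_0$, and let $R_0=\inf\{R>0:\gb(v_0,R)\ge\eta\}$. We split $P(v_0)/2=\int\sigma\,dT/T$ into three ranges. The first two are empty if $R_0=0$.

\begin{itemize}
\item For $T<\eta R_0$ we use Proposition \ref{crude}. By (\ref{A}) and $q\,d\rho/\rho=d\gb$,
\[
\int_0^{\eta R_0}A_0\,\frac{dT}T=3\int_0^\infty\min\Big\{1,\Big(\frac{\eta R_0}\rho\Big)^{1/2}\Big\}\,d\gb\le3(\eta+\eta^{1/2}).
\]

\item The range $\eta R_0\le T\le2R_0/\eta$ contributes at most $S\log(2/\eta^2)$.

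\item The range $T>2R_0/\eta$ is covered by the map $R\mapsto(1-2\beta^2)\ell(R)$, $R>R_0$. This map need not be monotone. Its logarithmic derivative is $1-q/\gb$, so the contribution is at most
\[
\int_{R_0}^\infty\sigma\big((1-2\beta^2)\ell(R)\big)\,\Big|1-\frac q\gb\Big|\,\frac{dR}R .
\]
By (\ref{Aprop}), the set where $A_0>\ve$ has $dR/R$-measure at most $3/\ve$, and there the integrand is at most $S/\eta$. Elsewhere $|1-q/\gb|\le1$ and (\ref{up}) applies.
\end{itemize}
The main term in (\ref{up}) integrates exactly:
\begin{equation}
\int_0^\infty\gb q\,\frac{dR}R=\int\gb\,d\gb=\frac{1-g_0^2}2 .
\label{exact}
\end{equation}
Altogether,
\[
P(v_0)\le\frac{1-g_0(v_0)^2+6K\ve}{1-2\beta^2}+C\eta^{1/2}+2S\Big(\log\frac2{\eta^2}+\frac3{\ve\eta}\Big).
\]
Given $\theta$, choose first $\eta$ and $\beta$, then $\ve$, and then $\delta$ small enough. For $S\le\delta$ the right-hand side is less than $1+\theta$. This proves Theorem \ref{T2}(i).

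\section{The continuation problem}

Before turning to the converse we must construct the solution and find out when it can be continued. Differentiating (\ref{eom}) gives, along almost every ray,
\begin{equation}
Dh_r=-\frac qr\,h_r+\frac{(3q-gw^2)\,w}{2r^2}.
\label{Dhr}
\end{equation}
An integration by parts turns (\ref{bc}) into a condition at the centre:
\begin{equation}
b(v):=h(v,0)=\frac{N-U}{g_0},\qquad U=\int_0^\infty\chi\,\gb_r\,dr=-\int_0^\infty(\gb-g_0)\,w\,\frac{dr}r .
\label{b}
\end{equation}
The wave equation at $r=0$ reads $h_r(v,0)=-2b'/g_0$.

\subsection{Local existence}

\begin{proof}[Proof of Proposition \ref{local}]
Let $\|\cdot\|$ be the $L^2(dr)$ norm, and suppose $\|h\|_{H^1}\le B$. Hardy's and Sobolev's inequalities give
\[
\|w\|+\|w/r\|+\|w/r\|_{L^1}\le C_B,\qquad |w|\le C_B\min(1,r^{1/2}).
\]
Hence $1/g_0$ and $\gb_r$ are bounded by $C_B$. Since $\gb_{rr}=(gw^2-2q)/r^2$, the source $\Sigma=-\gb_rw/2$ satisfies $\|\Sigma\|_{H^1}\le C_B$. For two such functions, with $\Delta$ denoting the difference,
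\begin{equation}
\sup_r|\Delta\log g|\le\|(w_1+w_2)/r\|\,\|\Delta w\|\le C_B\|\Delta h\| .
\label{lip}
\end{equation}
The same bound follows for $\sup|\Delta\gb|$ and $\|\Delta\Sigma\|$. It also holds for $|\Delta U|$, by the last form in (\ref{b}), because $\|(\gb-g_0)/r\|\le C_B$.

Take data $h_1$ at $v_1$ that satisfy (\ref{b}). On $[v_1,v_1+\tau]$ consider the functions with
\[
h(v_1)=h_1,\qquad\|h(v)\|_{H^1}\le B:=\|h_1\|_{H^1}+1,\qquad\|h(v)-h(v')\|\le B'|v-v'| .
\]
They form a closed subset of $C([v_1,v_1+\tau];L^2)$. Map $h$ to the solution of the linear problem
\[
\tilde h_v+\tfrac12\gb[h]\,\tilde h_r=\Sigma[h],\qquad\tilde h(v,0)=\frac{N-U[h]}{g_0[h]},\qquad\tilde h(v_1)=h_1 .
\]
The boundary value is Lipschitz in $v$ and matches $h_1(0)$ at $v_1$. The energy estimates for $\tilde h$ and $\tilde h_r$ give
\[
\|\tilde h\|_{H^1}^2\le\big(\|h_1\|_{H^1}^2+C'\tau\big)e^{C'\tau},
\]
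where $C'$ depends on $B$, $B'$ and the local Lipschitz norm of $N$. Also $\|\tilde h_v\|\le\frac12\|\tilde h_r\|+C_B$. So for $B'=B/2+C_B$ and small $\tau$ the set is mapped to itself. The $L^2$ estimate for a difference gives $\sup_v\|\Delta\tilde h\|^2\le C'\tau\sup_v\|\Delta h\|^2$, and the map is a contraction.

Starting from $h=0$, we obtain a unique solution for as long as $\|h\|_{H^1}$ stays bounded. It lies in $L^1$, because $\|\Sigma\|_{L^1}\le\sup|w|$, so $f$ is well defined. It is Lipschitz, because $b'$ is bounded and the source in (\ref{Dhr}) is $O(1+r^{-1/2})$, which is integrable along rays.

Suppose next that $|h_r|\le\Lambda$ on a bounded interval of $v$. Then $|w|\le\Lambda r$, $q\le\min(1,\Lambda^2r^2)$ and $|b'|\le\Lambda$. Therefore
\[
\frac d{dv}\|h\|^2\le b^2+C\Lambda\|h\|^2,\qquad\frac d{dv}\|h_r\|^2\le\Lambda^2+C\Lambda^2\|h\|\,\|h_r\| ,
\]
and the $H^1$ norm stays bounded. So $h_r$ is unbounded if $v_*<\infty$.

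Finally, fix $r_0>0$. A ray that has $r\ge r_0$ at a time in $[v_*-r_0,v_*)$ has had at least half that radius since $v=v_*-r_0$. On it $\int\xi^2dv\le4m\le2r$. Then (\ref{Dw}) bounds $w$, and (\ref{Dhr}) bounds $h_r$, uniformly over such rays. The blow-up is therefore confined to the centre.
\end{proof}

\subsection{No singularity in a weak field}

\begin{lemma}\label{L3}
For each $\eta>0$ there is an $\ve>0$ such that, if $g_0\ge\eta$ and $q\le\ve$ for all $v<v_*$, then $v_*=\infty$.
\end{lemma}

\begin{proof}
Here $K$ depends only on $\eta$. Fix $v_1<v_*$ and let $\Lambda=\sup_{v\le v_1}|h_r|$, which we may assume positive. Put $r_1=\ve^{1/2}/\Lambda$ and $x=r/r_1$. Let $F(x)=x$ for $x\le1$, and $F(x)=1+\log x$ for $x\ge1$. We claim that
\begin{equation}
q^{1/2}+|\xi|+|w|\le K\ve^{1/2}F(x).
\label{F}
\end{equation}
For $x\le1$ this follows from $|w|\le\Lambda r$. For $x\ge1$ we sum over dyadic shells $[\rho,2\rho]$. On a cone, $\xi$ changes across a shell by at most $(\int_\rho^{2\rho}dg)^{1/2}\le(2\ve)^{1/2}$. Along a ray, $D|w|\le|\xi|/(2r)$ by (\ref{Dw}), and $\int_\rho^{2\rho}\xi^2dr\le2m\le2\rho\ve/\eta$. So $|w|$ grows by at most $K\ve^{1/2}$ per shell, and (\ref{F}) holds.

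From (\ref{Dg}), (\ref{Dm}) and (\ref{F}) we get $|D\gb|\le K\ve r_1^{-1}(1+x)^{-1/2}$. Hence
\[
|E(v,0)|\le\frac{K\ve^{3/2}}{r_1}\int_0^\infty\Big(\frac{F^3}x+\frac F{(1+x)^{1/2}}\Big)\frac{dx}x\le K\ve\Lambda .
\]
Now $Z-\gb\chi=\int_r^\infty\chi\gb_\rho\,d\rho$, and (\ref{DZ}) gives $D(Z-\gb\chi)=E-\chi D\gb$. At $r=0$, where $\gb_r=0$, this reads $U'=E(v,0)-bg_0'$. Differentiating (\ref{b}) then gives $g_0b'=N'-E(v,0)$, so
\[
|h_r(v,0)|\le K\big(|N'|+\ve\Lambda\big).
\]
Every ray comes from the centre. In (\ref{Dhr}) the first term is damping, and the second integrates to at most $K\ve^{3/2}r_1^{-1}\int_0^\infty F^3x^{-2}dx\le K\ve\Lambda$. Thus
\[
\Lambda\le K\sup_{v\le v_1}|N'|+K\ve\Lambda .
\]
For $K\ve\le1/2$ this bounds $h_r$ on bounded intervals of $v$, and Proposition \ref{local} gives $v_*=\infty$.
\end{proof}

\section{Below the threshold}

In Sections 5.1 and 5.2 we assume that the solution is regular up to $v_0$, and that $g_0\ge\eta$ for all $v\le v_0$.

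\subsection{Weak news keep every scale weak}

Let $\hat q(v)$ be the supremum of $q$ up to advanced time $v$. It vanishes at $v=0$ and is continuous by (\ref{lip}). By (\ref{A}), $A\le3\hat q$. Also $m_\beta(R)\le\beta R\hat q/(2\eta)$.

Take $\beta=\eta^2/12$. As long as $3\hat q\le\ve_0$, inequality (\ref{down}) applies at every point up to time $v$ and gives
\[
\tfrac34\eta\hat q\le S+\tfrac14\eta\hat q+9K\hat q^2 .
\]
If $S$ is small in terms of $\eta$, a continuity argument yields
\begin{equation}
\hat q:=\hat q(v_0)\le4S/\eta .
\label{weak}
\end{equation}

\subsection{Little mass lingers at the centre}

Now let $\beta\le1/4$ be arbitrary, and let $S$ be small in terms of $\eta$ and $\beta$. To sum (\ref{down}) over an unlimited number of scales, we need
\begin{equation}
\int_0^\infty m_\beta(R)\,\frac{dR}{R^2}\le C\eta^{-2}\beta^{1/2}.
\label{linger}
\end{equation}
We obtain this from a weighted estimate of the $r^p$ type introduced by Dafermos and Rodnianski \cite{DR}, with $p=1/2$.

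Let $\mathcal T_R$ be the triangle bounded by the centre, the cone $v=v_0$ and the ray through $(v_0,R)$. Put $H=h-\chi(v_0,R)$, so that $w=H-\bar H$. By (\ref{eom}),
\[
\partial_v\big(r^{1/2}H^2\big)+\partial_r\big(\tfrac12\gb\,r^{1/2}H^2\big)=r^{-1/2}\big(\tfrac14\gb H^2-\tfrac12qH^2+qH\bar H\big).
\]
Integrate over $\mathcal T_R$. There is no flux through the centre or through the ray. On each cone, Hardy's inequality gives $\int r^{-1/2}\bar H^2dr\le\frac{16}9\int r^{-1/2}H^2dr$. So for $\hat q\le\eta/16$ the terms containing $q$ are absorbed, and
\[
\iint_{\mathcal T_R}r^{-1/2}w^2\,dr\,dv\le\frac{CR^{1/2}}\eta\int_0^RH(v_0,r)^2dr\le\frac{C}{\eta^2}R^{3/2}q(v_0,R).
\]
The last step uses $H^2=w^2+(r\bar H^2)_r$, $\bar H(v_0,R)=0$ and (\ref{basic}).

Let $r(v;R)$ be the ray through $(v_0,R)$, and let $v_\beta(R)$ be the time at which its radius is $\beta R$. The derivative $\lambda=\partial_Rr$ obeys $D\lambda=q\lambda/(2r)$ and equals $1$ at $v_0$. At $v_\beta$, therefore, $\lambda\ge\beta^{\hat q/\eta}\ge3/4$. Hence $-v_\beta'=2(\lambda-\beta)/\gb\ge1$. By (\ref{basic}),
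\[
m_\beta(R')\le(\beta R')^{1/2}\int_0^{\beta R'}r^{-1/2}\,w\big(v_\beta(R'),r\big)^2dr .
\]
Changing variable from $R'$ to $v_\beta$, we find
\[
\int_{R/2}^Rm_\beta(R')\,dR'\le(\beta R)^{1/2}\iint_{\mathcal T_R}r^{-1/2}w^2\,dr\,dv\le C\eta^{-2}\beta^{1/2}R^2q(v_0,R).
\]
Multiply by $R^{-3}$ and integrate in $R$. Since $\int q\,dR/R\le1$, this proves (\ref{linger}).

\subsection{The central redshift}

Under the assumptions of Sections 5.1 and 5.2, integrate (\ref{down}) over $dR/R$. The function $\ell(R)$ is now increasing, with logarithmic derivative at least $1-\hat q/\eta$. Using (\ref{Aprop}), (\ref{exact}) and (\ref{linger}), we obtain
\[
(1-3\beta)\big(1-g_0(v_0)^2\big)\le\frac{P(v_0)}{1-\hat q/\eta}+C\eta^{-2}\beta^{1/2}+18K\hat q .
\]
Given $\theta$, set $\eta=\theta^{1/2}/2$. Choose $\beta$, and then $\delta$, small enough. By (\ref{univ}) and (\ref{weak}), $S\le\delta$ implies $1-g_0^2\le P+\theta/2$. The last inequality of Section 3.3, with its own choice of parameters, gives $P\le1-g_0^2+\theta/2$ after reducing $\delta$ if necessary. Thus
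\begin{equation}
\big|g_0(v_0)^2-1+P(v_0)\big|\le\theta/2
\label{law}
\end{equation}
for as long as $g_0\ge\eta$.

If $P_*\le1-\theta$, then (\ref{law}) gives $g_0^2\ge\theta/2=2\eta^2$. Since $g_0$ is continuous and $g_0(0)=1$, it never reaches $\eta$. Hence (\ref{weak}) and (\ref{law}) hold for all $v<v_*$. For small $\delta$, Lemma \ref{L3} gives $v_*=\infty$. This proves Theorem \ref{T2}(ii). In this case $Dr\ge\eta/2$ everywhere, so every ray escapes to infinity.

Theorem \ref{T1}(ii) follows from (\ref{SP}), on taking $\theta=1/2$ and $P_-=\min(1/2,2\delta)$.

\section{Wave trains and random baths}

\subsection{A monochromatic train}

Let $N=\ve\sin\omega v$ for $0\le v\le L=2\pi k/\omega$, with $k$ a positive integer, and let $N=0$ otherwise. By scale invariance we may set $\omega=1$. Then $S\le\ve^2$, and for all $v$ and $T$
\[
\sigma_v(T)\le\ve^2\min\Big\{T^2,\ \frac12+\frac1{2T},\ \frac LT\Big\}.
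\]
On the other hand, $\sigma_L(T)=\ve^2\big(\frac12+O(1/T)\big)$ for $1\le T\le L$. Therefore
\[
P_*=\ve^2\big(\log k+O(1)\big).
\]
Fix $\theta$ and let $\ve$ be small enough. By Theorem \ref{T2}, the train collapses if $\ve^2\log k\ge1+\theta$, and stays regular forever if $\ve^2\log k\le1-\theta$.

The incoming power is $N^2/4$ by (\ref{Dm}), with mean value $\ve^2/8$. In ordinary units, the critical mean power of a train of $k$ cycles is thus
\begin{equation}
\mathcal L_{crit}=\frac{c^5}{8G\log k}\,\big(1+o(1)\big),\qquad k\to\infty .
\end{equation}

This settles the status of the variance criterion of \cite{BDV}. By (\ref{SP}) and Theorem \ref{T1}, $S>P_+/2$ always implies collapse. However, there are collapsing data with $S$ arbitrarily small, as Madden suspected \cite{Madden}.

\subsection{A random bath}

Let $n(v)$ be a stationary ergodic process with locally Lipschitz paths and finite, non-zero variance. Switch it on by taking $N=j\,n$, where $j$ is Lipschitz, $j=0$ for $v\le0$ and $j=1$ for $v\ge1$.

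Let $\sigma^n(T)$ be the variance of a path on $[-T,0]$. By the ergodic theorem it tends almost surely to a positive constant, so $\int_0^\infty\sigma^n\,dT/T=\infty$ almost surely. By stationarity,
\[
\mathrm{Prob}\big\{P(v)>P_+\big\}\ge\mathrm{Prob}\Big\{2\int_0^{v-1}\sigma^n(T)\,\frac{dT}T>P_+\Big\}\longrightarrow1\qquad(v\to\infty).
\]
By Theorem \ref{T1}(i), {\bf the bath collapses with probability one, whatever its amplitude.} No rare large fluctuation is needed: the conclusion holds even if $|n|$ never exceeds a given small number.

\section{Conclusions}

\begin{itemize}
\item In spherical symmetry, the fate of a past-trivial state is decided, up to absolute constants, by the functional $P$. As the classical symmetries require \cite{GV}, the criterion depends neither on the overall length scale nor on the initial string coupling.

\item For weak waves the threshold is $P_*=1$, with an error that vanishes with $S$ uniformly over all wave forms. Below it, the central redshift obeys $g_0^2\simeq1-P$.

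\item The first step of the pre-big bang scenario needs no strong initial waves. Any persistent spherical bath of the kind considered above will collapse.

\item We have not computed $P_\pm$, and we do not claim that the threshold is $1$ at finite amplitude. It does happen to be $1$ for a step of height $p$ in the news, which lies outside our Lipschitz class. There $P=p^2$ after the step, and the known self-similar solution forms a black hole exactly when $|p|>1$ \cite{ONT,BDV}.

\item Collapse here means the formation of a central singularity. Christodoulou's censorship theorem \cite{C99} shows that naked singularities are non-generic among data of bounded variation, but we do not exclude them for particular news. Nor do we determine which parts of the singularity inflate in the string frame, or what happens without spherical symmetry.
\end{itemize}

\end{document}
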